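\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\JS}{JS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\MF}{\mathcal{MF}_g}
\newcommand{\PMF}{\mathcal{PMF}_g}
\newcommand{\MRG}{\mathcal{MRG}}
\newcommand{\vg}{\vec\gamma}
\newcommand{\va}{\vec\alpha}
\newcommand{\ar}{\mathsf a}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Critical graphs in shrinking windows]{Critical graphs of Jenkins--Strebel differentials in shrinking windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

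\begin{abstract}
Arana-Herrera and Calderon proved that, on a closed Riemann surface of genus $g$, the critical graphs of the multi-curves of a given type and of extremal length at most $L^2$ equidistribute to the Kontsevich measure. We show that for $g\geq 3$, on every surface, this equidistribution and Mirzakhani's asymptotic count persist when the square root of extremal length is confined to a shrinking window $[L,L+L^{-\kappa}]$. In genus two we reach all windows much wider than $L^{1/7}$. For a random surface of any genus $g\geq2$ we find the exact threshold: the expected number of multi-curves in the window must tend to infinity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview.}
Fix a closed Riemann surface $X$ of genus $g\geq2$. Each simple closed multi-curve $\alpha$ is the horizontal foliation of exactly one quadratic differential $\JS(X,\alpha)$ on $X$. The area of this differential is the extremal length of $\alpha$, and its horizontal saddle connections form a metric ribbon graph, the \emph{critical graph}. Write $\ell_X:=\sqrt{\Ext_X}$. Arana-Herrera and Calderon \cite{AC23} proved that, as $\alpha$ runs over the multi-curves of a given type with $\ell_X(\alpha)\leq L$, the rescaled critical graphs equidistribute to the Kontsevich measure.

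A model for this theorem is the work of Aka, Einsiedler, and Shapira \cite{AES16} on the lattices orthogonal to integer vectors, where equidistribution takes place on individual spheres and not merely in balls. In this paper we ask how thin a window $L\leq \ell_X(\alpha)\leq L+h$ can be if its critical graphs are still to equidistribute. The theorem of \cite{AC23} covers $h\asymp L$. We show that in genus at least three $h$ can be any constant, and can even tend to zero polynomially.

\subsection*{Main result.}
We state the results here for an oriented non-separating simple closed curve $\gamma$. Arbitrary multi-curves are treated in Theorems \ref{thm:every} and \ref{thm:random}.

For $\alpha\in\Mod_g\cdot\gamma$ let $\Xi^1(X,\alpha)$ be the critical graph of $\JS(X,\alpha)$, scaled so that both boundary components have length one. It is a point of the moduli space $\MRG_{g-1,2}(1,1)$ of metric ribbon graphs. Let $\eta$ be the Kontsevich measure on this space, normalized to have mass one. Let $c_\gamma>0$ be the constant, independent of $X$, for which the number of $\alpha$ with $\ell_X(\alpha)\leq L$ is asymptotic to $c_\gamma L^{6g-6}$. Set
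\[
\eta^{L,h}_{X,\gamma}:=\frac{1}{(6g-6)\,hL^{6g-7}}
\sum_{\substack{\alpha\in\Mod_g\cdot\gamma\\ L\leq\ell_X(\alpha)\leq L+h}}\delta_{\Xi^1(X,\alpha)} .
\]
Throughout, $h=h(L)$ is positive and $h=o(L)$.

\begin{theorem}\label{thm:A}
For every $g\geq3$ there is $\kappa=\kappa(g)>0$ such that, if $h\geq L^{-\kappa}$, then for every $X\in\mathcal M_g$ and every bounded continuous function $f$,
\begin{equation}\label{eq:main}
\lim_{L\to\infty}\int f\,d\eta^{L,h}_{X,\gamma}=c_\gamma\int f\,d\eta .
\end{equation}
For $g=2$ the same holds whenever $h/L^{1/7}\to\infty$.
\end{theorem}

The case $f=1$ is an asymptotic formula for the number of curves in the window. In particular, for $g\geq3$ the gaps between consecutive values of $\ell_X$ near $L$ are $O(L^{-\kappa})$, even among curves whose critical graphs lie in a prescribed non-empty open set.

If a set of surfaces of small measure may be excluded, we obtain the whole range.

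\begin{theorem}\label{thm:B}
Let $g\geq2$, and give $\mathcal M_g$ a finite measure in the Lebesgue class. Then \eqref{eq:main} holds in measure, for every bounded continuous $f$, if and only if $hL^{6g-7}\to\infty$.
\end{theorem}

This includes the windows $N\leq\Ext_X(\alpha)\leq N+1$, the closest analogue of the spheres of \cite{AES16}. We do not prove that these windows work on every surface, nor that bounded windows work on every surface of genus two.

\subsection*{Main ideas of proof.}
We use the theorem of \cite{AC23} for wide windows, and prove that narrow windows behave like wide ones.

Apply the Teichm\"uller flow to $\JS(X,\alpha/L)$ for time $\log R$, where $R$ is a small power of $L$. Since the critical graph barely depends on the vertical foliation, the weighted count becomes a bilinear sum. One variable runs over $O(R^{6g-6})$ mapping classes, each of which contributes a thin shell in a fixed period chart. The other runs over the lattice points of the chart and carries all information about the type of the curve and its critical graph. The Cauchy--Schwarz inequality removes this information. What remains is to show that most lattice points lie in the expected number of shells.

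When the shells are thicker than the lattice spacing, this follows from transversality, and that gives the result in genus two. For thinner shells, Poisson summation produces further terms, which are large only where the intersection of two shells nearly lies in a rational hyperplane. Now the Hessian of extremal length is a Hodge inner product, and so is compatible with the intersection form. This forces such a hyperplane to pass close to the origin, and forces the two Hessians to nearly agree along the intersection. The first constraint bounds the extra terms by an incidence argument. The second is rarely satisfied, and supplies a power saving.

\subsection*{Related results.}
The asymptotic count of simple closed curves is due to Mirzakhani \cite{Mir08}. The hyperbolic counterpart of \cite{AC23} is \cite{AC22}; see also \cite{ES24} for the lengths of individual components. Eskin, Mirzakhani, and Mohammadi \cite{EMM22} counted simple closed geodesics with a power saving, and Arana-Herrera \cite{Ara20,Ara21} did the same for orbits in Teichm\"uller space and for filling curves. These savings come from exponential mixing, and for curves they give windows of width $L^{1-\epsilon}$ with a small unspecified $\epsilon$. On the modular torus, where simple closed curves are primitive vectors of $\ZZ^2$, Risager \cite{Ris26} obtains an error term $o(L)$.

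Several of our tools are borrowed. Splitting an orbit count into a bilinear form is modeled on the use of Vinogradov's method by Bourgain and Kontorovich \cite{BK14}. The transversality estimate is in the spirit of Kaufman \cite{Kau68}, and the second moment over moduli space is in the spirit of Schmidt \cite{Sch60}. The K\"ahler structure behind the Hessian of extremal length is due to Dumas \cite{Dum15}. We also use the norm of Avila, Gou\"ezel, and Yoccoz \cite{AGY06,AG13}, Forni's estimate for the Hodge norm \cite{For02}, and the double count of K\H{o}v\'ari, S\'os, and Tur\'an \cite{KST54}.

\subsection*{Organization of paper.}
Section \ref{sec:prelim} fixes notation and states the results we quote. In \S\ref{sec:discard} we show that a small set of directions accounts for few multi-curves in any one window. In \S\ref{sec:geom} we study the geometry of the shells, and in \S\ref{sec:moments} we estimate their second moments. The main theorems are proved in \S\ref{sec:equi}.

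\section{Preliminaries}\label{sec:prelim}

\subsection*{Outline of this section.}
We recall the theorem of \cite{AC23} and the facts we need about period coordinates, the Hodge norm, and the AGY norm.

\subsection*{Notation.}
Put $d:=6g-6$ and $e(t):=e^{2\pi it}$. Constants $c$, $C$, and those implicit in $\ll$, $\asymp$, $O(\cdot)$ may depend on the fixed data (surface, type of multi-curve, test functions, charts, cutoffs). They never depend on the parameters $L,h,R,\xi$ or on a mapping class.

Let $\MF$ be the space of measured foliations, $\mu$ its Thurston measure, and $Q(X)$ the space of quadratic differentials on $X\in\mathcal T_g$. Let $\JS(X,\cdot)\colon\MF\to Q(X)$ be the Hubbard--Masur homeomorphism \cite{HM79}. For $Z\subseteq\PMF$ put $\mu^X(Z):=\mu\{\lambda:[\lambda]\in Z,\ \ell_X(\lambda)\leq1\}$. We use two facts about extremal length; see \cite{GM91}. First, $\ell_X(\lambda)=\max_\nu i(\lambda,\nu)/\ell_X(\nu)$. Second, $X\mapsto\Ext_X(\lambda)$ is $C^1$, and its differential is a fixed non-zero multiple of $\JS(X,\lambda)\in Q(X)=T^*_X\mathcal T_g$ (Gardiner's formula).

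\subsection*{Critical graphs.}
Fix an ordered, oriented simple closed multi-curve $\vg$. For $\va\in\Mod_g\cdot\vg$ write $\alpha\in\MF$ for the foliation giving weight one to each component. Let $\MRG$ be the moduli space of tuples of metric ribbon graphs, one for each complementary component of $\vg$, whose boundary lengths match across $\vg$ and add up to $2$. If the horizontal foliation of $q$ is a multiple of $\alpha$, its rescaled critical graph is a point $\Xi^1(q,\va)\in\MRG$. Put $\Xi^1(X,\va):=\Xi^1(\JS(X,\alpha),\va)$. Let $\eta$ be the fibered Kontsevich measure \cite[Definition 5.3]{AC23}, normalized to have mass one. It has no atoms.

\begin{theorem}[{\cite[Theorem 6.2 and (6.1)]{AC23}}]\label{thm:AC}
There is $c_{\vg}>0$ such that, for every $X\in\mathcal T_g$ and every bounded continuous $f\colon\MRG\to\RR$,
\[
\lim_{L\to\infty}L^{-d}\sum_{\va\in\Mod_g\cdot\vg,\ \ell_X(\alpha)\leq L}f(\Xi^1(X,\va))=c_{\vg}\int f\,d\eta .
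\]
\end{theorem}

\subsection*{Period coordinates.}
Let $\cQ$ be the principal stratum of marked quadratic differentials, of arbitrary area. It carries a flat bundle $H$ of rank $d$, the odd real cohomology of the holonomy double cover, with symplectic form $\ip vw=\frac12\int v\wedge w$. We write $v^\perp$ for the symplectic complement of $v$. Period coordinates are $q\mapsto(x,y):=([\operatorname{Im}\sqrt q],[\operatorname{Re}\sqrt q])$, and the area of $q$ is $\ip yx$.

A \emph{box} is a product $U\times V$ of small balls in these coordinates, on whose closure one triangulation by saddle connections persists. Its \emph{plaques} are the sets $\{x\}\times V$. The horizontal foliation $\lambda_x$ of $(x,y)$ depends only on $x$. The map $x\mapsto\lambda_x$ is a homogeneous, piecewise linear chart of $\MF$ which takes symplectic volume to a fixed multiple of $\mu$. For every $X$ we have $\JS(X,\lambda)\in\cQ$ for almost every $\lambda$. See \cite{HM79} and \cite[\S5]{Dum15}.

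In a box we identify $H$ with Euclidean space $\RR^d$ so that the classes which are integral on relative cycles form $\ZZ^d$. If $M\lambda_x$ is an integral multi-curve then $Mx\in\ZZ^d$, since the corresponding horizontal cylinders have integer heights.

\subsection*{The Hodge norm.}
The odd holomorphic classes on the double cover have the form $Jv+iv$, with $v\in H$. Here $J^2=-1$, and $\ip{Jv}{w}$ is the Hodge inner product. We call any inner product of this form \emph{compatible}. A compatible norm satisfies $|\ip vw|\leq\|v\|\|w\|$, and the eigenvalues of one compatible inner product relative to another come in reciprocal pairs.

The tangent space of $Q(X)\cap\cQ$ consists of the odd holomorphic classes. So $Q(X)\cap\cQ$ is locally a real-analytic graph $y=y(x)$, with $dy=J$ and $y=Jx$. Hence extremal length $E(x)=\ip{y(x)}x$ satisfies
\begin{equation}\label{eq:hess}
dE(v)=2\ip yv,\qquad \nabla^2E(v,w)=2\ip{Jv}w .
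\end{equation}
In particular, its Hessian is positive definite with constant determinant.

\subsection*{The AGY norm.}
For $v\in H\otimes\mathbb C$, let $\|v\|_q$ be the supremum of $|v(s)|/|s|_q$ over saddle connections $s$ of the double cover. This defines a complete, scale-invariant Finsler metric on $\cQ$ \cite{AGY06}. We use the following fact \cite[Proposition 5.3]{AG13}, \cite[Proposition 4.1]{AC23}.

\begin{proposition}\label{prop:AGY}
If $\|v\|_q<1/2$, the straight path from $q$ with velocity $v$ exists in $\cQ$ up to time one, and the norms at its two ends differ by a factor of at most $2$.
\end{proposition}

If $q=(x,y)$ and $v,w\in H$ have norm less than $1/4$, then both $(x+v,y+w)$ and $(x-v,y-w)$ have positive area. Adding these areas, and then replacing $w$ by $-w$, gives $|\ip wv|<\operatorname{area}(q)$. Volume is given by the top power of the symplectic form, so
\begin{equation}\label{eq:ball}
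\vol\{v\in H:\|v\|_q\leq1\}\ll_g\operatorname{area}(q)^{d/2}\qquad\text{for all }q\in\cQ .
\end{equation}

\subsection*{The flow.}
For $R\geq1$ put $\ar_R(x,y):=(Rx,y/R)$. This is the Teichm\"uller flow for time $-\log R$, and it preserves $\Xi^1$. It preserves the Masur--Veech measure, which is finite and ergodic on the unit area locus of $\cQ/\Mod_g$ \cite{Mas82,Vee82}. Lengths of saddle connections change by a factor of at most $R$. Thus, for $v\in H$ transported in parallel,
\begin{equation}\label{eq:flow}
R^{-1}\|v\|_q\leq\|v\|_{\ar_Rq}\leq R\|v\|_q .
\end{equation}
So $\ar_R$ is $R^2$-Lipschitz, and does not lengthen paths contained in plaques.

Let $H^0:=x^\perp\cap y^\perp$. Let $D(q,R)$ be the Hodge operator norm of parallel transport on $H^0$ from $q$ to $\ar_Rq$. This map is symplectic, so its inverse has the same norm. By Forni \cite[\S2]{For02}, the logarithm of the Hodge norm of a vector of $H^0$ changes along the flow at rate at most $1$, and at a rate bounded away from $1$ over each compact subset of $\cQ/\Mod_g$.

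\section{Exceptional directions}\label{sec:discard}

\subsection*{Outline of this section.}
Fix $X\in\mathcal T_g$. We bound the number of multi-curves in a window whose directions lie in a given set. We then describe the set of directions that will be discarded.

\subsection*{Lattice points in thin shells.}
Give $\PMF$ a metric that is locally bi-Lipschitz to the train track charts.

\begin{proposition}\label{prop:shell}
Let $L^{-1/5}\leq h\leq L$, let $Z\subseteq\PMF$, and let $Z^+$ be the $L^{-1/2}$-neighborhood of $Z$. The number of integral multi-curves $\alpha$ with $[\alpha]\in Z$ and $L\leq\ell_X(\alpha)\leq L+h$ is at most
\[
C_X\big(\mu^X(Z^+)+o(1)\big)hL^{d-1},
\]
where $C_X$ depends only on $X$, and $o(1)\to0$ as $L\to\infty$, uniformly in $h$ and $Z$.
\end{proposition}

\begin{proof}
It suffices to work in a closed cone interior to a train track chart, in which integral multi-curves are points of $\ZZ^d$. Hyperbolic length functions are convex in such a chart \cite[Appendix A]{Mir04}. Hence so are their rescaled limits $i(\cdot,\nu)$, and so is $\ell:=\ell_X$. By convexity and homogeneity, $\ell$ is Lipschitz on a slightly larger cone, and $|\nabla\ell|\asymp1$ wherever the gradient exists. For $h\geq1$ the claim follows by placing a unit cube at each point counted.

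Let $h<1$, and tile $\RR^d$ by cubes of side $S:=L^{1/4}$. By polar coordinates, the points counted lie in $O(\mu^X(Z^+)(L/S)^{d-1})$ cubes, and each cube contains $O(S^{d-1})$ of them.

Call $u\in\RR^d$ \emph{resonant} if the segment $[-1/h,1/h]u$ passes within $1/S$ of $\ZZ^d\setminus0$. Call a cube \emph{regular} if on it $\ell$ is within $h$ of an affine function $l$ whose gradient has size $\asymp1$ and is not resonant. The number of points counted in a regular cube centered at $n_0$ is at most
\[
\sum_{n\in\ZZ^d}\Psi_1\Big(\frac{n-n_0}S\Big)\Psi_2\Big(\frac{l(n)-L}h\Big),
\]
for suitable fixed Schwartz functions $\Psi_1,\Psi_2\geq0$ with Fourier support in the unit ball. By Poisson summation this sum equals the corresponding integral, which is $O(hS^{d-1})$. So it is enough to show that only $o(h)(L/S)^{d-1}$ irregular cubes meet the shell.

Let $l$ be tangent to $\ell$ at a point $x$ of a cube $B$. Let $m(t)$ be the mean of the non-negative convex function $\ell-l$ on the sphere of radius $t$ about $x$. With $t=2\operatorname{diam}B$,
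\[
\sup_B(\ell-l)\ll m(t)\leq tm'(t)\ll S^{2-d}\Delta\ell(CB).
\]
By homogeneity, the positive measure $\Delta\ell$ gives mass $O(SL^{d-2})$ to the $CS$-neighborhood of the shell. So the right-hand side exceeds $ch$ for at most $O((L/S)^{d-1}S^2/(Lh))$ cubes. This is acceptable, since $S^2/L=o(h^2)$.

In every other irregular cube, $\nabla\ell$ is resonant almost everywhere. The directions of resonant vectors of size $\asymp1$ have spherical measure
\[
\ll\sum_{0<|k|\ll1/h}(S|k|)^{1-d}\ll S^{1-d}/h .
\]
By convexity and \eqref{eq:hess}, the map $\nabla(\ell^2)$ is injective with constant Jacobian off a null set. So the directions $x$ at which $\nabla\ell$ is resonant also have measure $O(S^{1-d}/h)$. They fill $O((L/S)^{d-1}S^{1-d}/h)$ cubes meeting the shell, and $S^{1-d}=o(h^2)$.
\end{proof}

\subsection*{Typical directions.}
A \emph{compact cone} in $\cQ/\Mod_g$ is the set of positive multiples of a compact set. The closed AGY $1$-neighborhood of a compact cone is again one.

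\begin{lemma}\label{lem:typical}
There is $b=b(g)\in(0,1/4)$ with the following property. Let $\varepsilon>0$, and let $\mathcal K\subseteq\PMF$ be a compact set of directions $[\lambda]$ with $p=\JS(X,\lambda)\in\cQ$. Then there is a compact cone $\mathcal C$ such that, for all large $R$,
\[
\ar_Rp\in\mathcal C\quad\text{and}\quad D(p,R)\leq R^{1-2b}
\]
outside a subset of $\mathcal K$ of $\mu^X$-measure at most $\varepsilon$.
\end{lemma}

\begin{proof}
Cover the unit area differentials over $\mathcal K$ by finitely many boxes in which $Q(X)$ is a graph and segments in plaques have AGY length at most $1$. Let $\mathcal C_0$ be a compact cone and $\mathcal C$ its $1$-neighborhood. If $\ar_Rp\notin\mathcal C$, then the image of the whole plaque of $p$ misses $\mathcal C_0$. By Fubini's theorem and invariance of the Masur--Veech measure, such $p$ have measure at most $\varepsilon/2$ for every $R$, once $\mathcal C_0$ is large enough.

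For the second condition, take instead a cone $\mathcal C_0$, depending only on $g$, that carries more than half of the Masur--Veech measure. By the theorems of Birkhoff and Fubini, almost every plaque contains a point whose orbit asymptotically spends more than half of its time in $\mathcal C_0$. The orbit of $p$ then does so in the $1$-neighborhood of $\mathcal C_0$. There Forni's rate is at most $1-4b$, for some $b=b(g)>0$. So for almost every $p$ we have $D(p,R)\leq R^{1-2b}$ for all large $R$.
\end{proof}

\section{The geometry of branches}\label{sec:geom}

\subsection*{Outline of this section.}
We first show that critical graphs are nearly constant on plaques. We then describe the branches along which $\ar_RQ(X)$ crosses a box. The two main estimates are that these branches point in well spread directions (Proposition \ref{prop:spread}) and that their Hessians rarely agree (Proposition \ref{prop:flat}).

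\subsection*{Variation along plaques.}
From now on $f\colon\MRG\to\RR_{\geq0}$ is either constant, or continuous with compact support. Fix a box $U\times V$ and $M\geq1$. For $n\in\ZZ^d\cap MU$ put
\[
f^+(n):=\sum_{\va}\ \sup_{y\in V}f\big(\Xi^1((n/M,y),\va)\big),
\]
where the sum is over the boundedly many $\va\in\Mod_g\cdot\vg$ with $\alpha=M\lambda_{n/M}$. Define $f^-(n)$ in the same way with the infimum.

\begin{lemma}\label{lem:plaque}
As $M\to\infty$, we have $\sum_n(f^+(n)-f^-(n))=o(M^d)$.
\end{lemma}

\begin{proof}
Fix $y_*\in V$. For almost every $x\in U$, the surface $(x,y_*)$ has no horizontal saddle connection and $\lambda_x$ is uniquely ergodic \cite{Mas82,Vee82}. Fix such an $x$. Let $x_m\to x$, and let $e_m$ be a horizontal saddle connection of $(x_m,y_*)$. The length of $e_m$ tends to infinity. Every limit of the normalized length measures on the $e_m$ therefore comes from an invariant transverse measure, and so is normalized area.

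Consider the map $(x_m,y_*)\to(x_m,y)$ that is affine on triangles. It preserves the horizontal measured foliation, so it identifies critical graphs. In each triangle it multiplies horizontal lengths by the ratio of areas. Hence it multiplies the length of $e_m$ by a factor tending to $\ip yx/\ip{y_*}x$, uniformly in $y\in V$. This limit is the same for all edges, so the rescaled edge lengths vary by $o(1)$ on the plaque of $x_m$.

Thus the bounded function equal to $f^+(n)-f^-(n)$ on $(n+[0,1)^d)/M$ tends to zero almost everywhere. Apply dominated convergence.
\end{proof}

\subsection*{Branches.}
Fix $X$ and a smooth, compactly supported $\beta\colon Q(X)\cap\cQ\to[0,1]$. Given a box, let $\chi\geq0$ be smooth and compactly supported in the concentric box $\frac12U\times\frac12V$. For $\phi\in\Mod_g$ and $x\in U$ put
\begin{align*}
p_\phi(x)&:=\JS(X,\phi^{-1}\lambda_x/R),& q_\phi(x)&:=\phi\,\ar_R\,p_\phi(x),\\
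E_\phi(x)&:=\operatorname{area}(p_\phi(x)),& a_\phi(x)&:=\beta(p_\phi(x))\,\chi(q_\phi(x)).
\end{align*}
The function $E_\phi$ is homogeneous of degree two. Let $\Phi$ be the set of $\phi$ for which some $x_\phi\in U$ satisfies
\begin{equation}\label{eq:Phi}
a_\phi(x_\phi)\neq0\quad\text{and}\quad D(p_\phi(x_\phi),R)\leq R^{1-b}.
\end{equation}
Fix such an $x_\phi$, and write $\bar p_\phi:=p_\phi(x_\phi)$ and $q_\phi(x_\phi)=(x_\phi,\bar y_\phi)$. Let $A_\phi$ be the symplectic map from $H$ at $q_\phi(x_\phi)$ to $H$ at $\bar p_\phi$ given by $\phi^{-1}$ and parallel transport along the flow.

\begin{proposition}\label{prop:branch}
Every point of $\cQ$ is the center of a box, depending on $\beta$ but not on $R$, for which the following hold uniformly in $R\geq1$ and $\phi\in\Phi$.
\begin{enumerate}
\item For all $x\in U$, the point $q_\phi(x)=(x,y_\phi(x))$ lies in the box. The functions $E_\phi$ and $y_\phi$ have bounded holomorphic extensions to a fixed complex neighborhood of $\overline U$, and $a_\phi$ is bounded in every $C^m$.
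\item We have $dE_\phi=2\ip{y_\phi}\cdot$. If $G_\phi:=\nabla^2E_\phi$, then $\frac12R^2G_\phi$ is compatible, and, as a quadratic form,
\[
R^{-4}|v|^2\ll G_\phi(v)\ll|v|^2,\qquad G_\phi(y_\phi)\ll R^{-4}.
\]
\item For a small constant $c$, the \emph{shadows} $\mathcal S_\phi:=\bar y_\phi+\{v:\|RA_\phi v\|_{\bar p_\phi}\leq c\}$ satisfy $y_\phi(U)\subseteq\mathcal S_\phi\subseteq V$, have volume $\asymp R^{-d}$, and have bounded overlap. In particular $\#\Phi\ll R^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $A=A_\phi$ and $p=\bar p_\phi$. The point $p$ lies in the compact support of $\beta$, and \eqref{eq:flow} says that $A/R$ and $A^{-1}/R$ do not increase AGY norms. Choose a box, and then $c<1/8$ so small that $\mathcal S_\phi\subseteq V$. Then shrink $U$ so that its diameter in the AGY norms of the box is some $\epsilon$ much smaller than $c$.

The map $\phi^{-1}\ar_R^{-1}$ takes straight paths to straight paths. Hence it sends $(x,y)\in U\times\mathcal S_\phi$ to the point with coordinates $(Ax/R,RAy)$ near $p$. This point lies in a fixed compact subset of $\cQ$. By proper discontinuity, a given $y$ therefore lies in boundedly many shadows. The volume estimate holds because $A$ is symplectic.

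Near $p$, the space $Q(X)$ is an analytic graph $y=y_p(x)$ of uniform size, with area function $E_p$. For $x\in U$, the point $(Ax/R,y_p(Ax/R))$ is within $O(\epsilon)$ of $p$. It has horizontal foliation $\phi^{-1}\lambda_x/R$, so it is $p_\phi(x)$. Consequently
\begin{equation}\label{eq:formula}
E_\phi(x)=E_p(Ax/R),\qquad y_\phi(x)=R^{-1}A^{-1}y_p(Ax/R)\in\mathcal S_\phi .
\end{equation}
This proves (1) and (3). By \eqref{eq:hess}, $G_\phi(v)$ is $2R^{-2}$ times the squared Hodge norm of $Av$ at $p_\phi(x)$. Moreover $RAy_\phi$ is the real period of $p_\phi(x)$, which is bounded. Together with \eqref{eq:flow} this gives (2).
\end{proof}

Until \S\ref{sec:equi} we fix such a box. We also use $i,j$ to denote elements of $\Phi$. Let $\theta_{ij}(x)$ be the angle between the lines spanned by $\nabla E_i(x)$ and $\nabla E_j(x)$. It is uniformly Lipschitz in $x$, and comparable to the angle between $y_i(x)$ and $y_j(x)$. Put
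\[
W_{ij}(x):=\ker dE_i(x)\cap\ker dE_j(x).
\]

\begin{proposition}\label{prop:spread}
For every $x\in U$, every line through the origin, and every $r\leq1$, the number of $j\in\Phi$ for which $y_j(x)$ makes an angle at most $r$ with the line is $O(1+R^dr^{d/2})$.
\end{proposition}

\begin{proof}
Put $\rho:=\min(R,r^{-1/2})$ and $z_j:=\ar_\rho^{-1}q_j(x)$. Define a norm on $\RR^d$ by $|v|_j:=\|\rho v\|_{z_j}$. By \eqref{eq:flow},
\[
|v|_j\ll\rho^2|v|\qquad\text{and}\qquad|v|_j\leq\|RA_jv\|_{p_j(x)}.
\]
So $\mathcal S_j$ has bounded diameter for $|\cdot|_j$. Also $|y_j(x)|_j\leq1$, since $\rho y_j(x)$ is the real period of $z_j$.

For any small $c'$, the indices being counted split into $O_{c'}(1)$ classes such that, for $i,j$ in one class, $y_j(x)-y_i(x)=sy_i(x)+v$ with $|s|\leq c'$ and $|v|\leq c'\rho^{-2}$. We can thus arrange that $|y_j(x)-y_i(x)|_i<1/2$. Proposition \ref{prop:AGY} at $z_i$ then gives $|\cdot|_i\leq2|\cdot|_j$. So all shadows of the class of $i$ lie in one ball of bounded radius for $|\cdot|_i$. By \eqref{eq:ball} this ball has volume $O(\rho^{-d})$. Hence the class has $O((R/\rho)^d)$ members.
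\end{proof}

\subsection*{Flat pairs.}
Call $\{i,j\}$ a \emph{flat pair} if at some $x\in U$ we have $\theta_{ij}(x)\geq R^{-b}$ and
\[
|G_i(w)-G_j(w)|\leq R^{-1}(G_i(w)+G_j(w))\qquad\text{for all }w\in W_{ij}(x).
\]

\begin{proposition}\label{prop:flat}
There are $O(R^{2d-b/24})$ flat pairs.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the dependence on $x$.}
Let $\bar G_j$ be the Hessian $G_j$ at $x_j$. Let $H_j$ be its composition with the projection to $\bar y_j^\perp$ along $x_j$, which is $\bar G_j$-orthogonal. Put $\sigma_j:=\|H_j\|^{1/2}$. Since $\bar y_j^\perp=H^0\oplus\RR\bar y_j$, condition \eqref{eq:Phi} gives $\sigma_j\ll R^{-b}$. Compatibility gives
\[
|\ip vw|\ll R^2\,\bar G_j(v)^{1/2}\sigma_j\qquad\text{for unit }w\in\bar y_j^\perp .
\]
Taking $v\in\bar y_j^\perp$ bounded with $\ip vw=1$, for a suitable $w$, shows that $\sigma_j\gg R^{-1}$. Taking $v\in\mathcal S_j-\bar y_j$, so that $\bar G_j(v)\ll R^{-4}$, shows that
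\begin{equation}\label{eq:thin}
\mathcal S_j\text{ lies within distance }O(R^{-b})\text{ of }\RR\bar y_j .
\end{equation}
As $H_j(\bar y_j)\ll R^{-4}$, we also have $|H_j(\bar y_j,w)|\ll\sigma_j^2R^{-1}|w|$ for all $w$.

Any $x\in U$ can be written as $s(x_j+w)$ with $s\asymp1$ and $w\in\bar y_j^\perp$ bounded. Then $A_jw/R$ has norm $O(\sigma_j)$. By \eqref{eq:formula} and homogeneity, at $x$ we have $G_j=(1+O(\sigma_j))\bar G_j$, and $|dE_j(v)|\ll\sigma_j^2|v|$ for $v\in\bar y_j^\perp$. So a unit vector $u\in\ker dE_j(x)$ has $x_j$-component $O(\sigma_j^2)$, and $G_j(u)=H_j(u)+O(\sigma_j^3)$.

\emph{Step 2: a polynomial relation.}
Order each flat pair as $(i,j)$ with $\sigma_j\leq\sigma_i$, and let $x$ witness its flatness. On a bounded vector $u\in\bar y_i^\perp\cap\bar y_j^\perp$, both $dE_i(x)$ and $dE_j(x)$ are $O(R^{-2b})$. So $u$ is within $O(R^{-b})$ of $W_{ij}(x)$, and Step 1 yields $H_i(u)=H_j(u)+O(\sigma_i^2R^{-b})$. Define
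\[
P_i(v,w):=H_i\big(\ip{\bar y_i}vw-\ip{\bar y_i}wv\big).
\]
If $v=\bar y_j$ and $w\in v^\perp$ is bounded, the argument of $H_i$ is such a vector $u$. Therefore
\[
P_i(v,w)=\ip{\bar y_i}v^2H_j(w)+O(\sigma_i^2R^{-b}).
\]

Now fix two indices, called $1$ and $2$, with $\sigma_2\leq\sigma_1$ and with angle at least $R^{-b/4}$ between $\bar y_1$ and $\bar y_2$. If $(1,j)$ and $(2,j)$ are ordered flat pairs, then for $v=\bar y_j$ and bounded $w\in v^\perp$,
\begin{equation}\label{eq:poly}
\ip{\bar y_2}v^2P_1(v,w)-\ip{\bar y_1}v^2P_2(v,w)=O(\sigma_1^2R^{-b}).
\end{equation}

This relation is non-trivial. Indeed, there is a unit vector $v_0\in\bar y_1^\perp$ at which each of the quadratic forms $H_1(v)$, $\ip{\bar y_2}v^2$, and $\dist(v,\RR\bar y_1)^2$ is comparable to its norm on $\bar y_1^\perp$. Choose bounded vectors $w_0\in v_0^\perp$ and $w_1$ with $\ip{\bar y_1}{w_0}=\ip{v_0}{w_1}=1$. Substitute $w=\ip v{w_1}w_0-\ip v{w_0}w_1$, which lies in $v^\perp$, into the left side of \eqref{eq:poly}. The result is a homogeneous polynomial $P(v)$ of degree six with
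\[
P(v_0)=\ip{\bar y_2}{v_0}^2H_1(v_0)\gg\sigma_1^2R^{-b/2}.
\]

\emph{Step 3: counting.}
By \eqref{eq:poly}, \eqref{eq:thin}, and homogeneity, the shadow of each such $j$ lies in $\{v\in V:|P(v)|\leq CR^{-b/2}\|P\|\}$. By the Remez inequality \cite{BG73}, this set has volume $O(R^{-b/12})$. So there are $O(R^{d-b/12})$ such $j$.

By \eqref{eq:thin} and Proposition \ref{prop:spread}, the angle condition on the two fixed indices fails for only $O(R^{2d-bd/8})$ pairs. In total, then, there are $O(R^{3d-b/12})$ triples $(i,i',j)$ with $(i,j)$ and $(i',j)$ ordered flat pairs. By the Cauchy--Schwarz inequality, the square of the number of flat pairs is at most $\#\Phi$ times this.
\end{proof}

\section{Second moments of shells}\label{sec:moments}

\subsection*{Outline of this section.}
We bound a sum of oscillating functions concentrated on the shells $\{E_j=1\}$, first in $L^2$ and then in mean square over a lattice. The goal is Proposition \ref{prop:discrete}.

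\subsection*{The continuous estimate.}
For a function $\psi$ on $\RR$ and $\xi\geq2$, write
\[
\psi_\xi(u):=\xi\psi(\xi(u-1)).
\]
In this section $\psi$ ranges over a bounded subset of the Schwartz space, and $\widehat\psi$ is supported in $I:=\{1/2\leq|t|\leq2\}$.

For the moment let $(E_j,a_j)_{j\in\Phi}$ be any finite family of real functions on a ball in $\RR^d$. Assume that they are uniformly bounded in every $C^m$, that $|\nabla E_j|\gg1$, and that the $a_j$ are supported in a fixed compact subset. Put $F_j:=a_j\cdot\psi_\xi\circ E_j$, so that $\int|F_j|^2\ll\xi$. For $\omega\in\RR^d$ put
\[
\mathcal R_{ij}(\omega):=\{x:|t\nabla E_i(x)-t'\nabla E_j(x)-\omega|\leq\xi^{-9/20}\text{ for some }t,t'\in I\}.
\]

\begin{lemma}\label{lem:local}
Let $\vartheta\geq0$ satisfy $|\nabla^m\vartheta|\ll_m\xi^{m/2}$ for all $m\geq0$. Then for every $A$,
\[
\Big|\int\vartheta F_i\overline{F_j}\,e(-\xi\omega\cdot x)\,dx\Big|\leq\int_{\mathcal R_{ij}(\omega)}\vartheta|F_iF_j|+O_A\big(\xi^{-A}(1+|\omega|)^{-d-1}\big).
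\]
\end{lemma}

\begin{proof}
Use a partition of unity at scale $\xi^{-1/2}$. Bound trivially the pieces supported in $\mathcal R_{ij}(\omega)$. On any other piece, write both copies of $\psi$ by Fourier inversion. This produces the phases $\xi(tE_i-t'E_j-\omega\cdot x)$ with $t,t'\in I$. After rescaling the piece to unit size, these phases have gradient $\gg\xi^{1/20}(1+|\omega|)$ and bounded higher derivatives. Integrate by parts repeatedly.
\end{proof}

\begin{corollary}\label{cor:cont}
Suppose that at each point at most $m(r)$ of the vectors $\nabla E_j$ make an angle at most $r$ with any one line. Then
\[
\int\Big|\sum_jF_j\Big|^2\ll\xi\,m(C\xi^{-9/20})\,\#\Phi+\xi^{-10}(\#\Phi)^2 .
\]
\end{corollary}

\begin{proof}
On $\mathcal R_{ij}(0)$ the two gradient lines make an angle $O(\xi^{-9/20})$. Apply Lemma \ref{lem:local} and the inequality $2|F_iF_j|\leq|F_i|^2+|F_j|^2$.
\end{proof}

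We will also need a uniform version of van der Corput's lemma.

\begin{lemma}\label{lem:vdc}
Let $\varphi$ be holomorphic and $O(1)$ on the polydisc of radius $10$ in $\mathbb C^m$, and real on $\RR^m$. Let $a\in C^1_c((-1,1)^m)$ and $\xi^{-1}\leq\lambda\leq1$. Then
\[
\Big|\int a\,e(\xi\varphi)\Big|\leq\int_{\{|\nabla\varphi|+\|\nabla^2\varphi\|\leq C_m\lambda\}}|a|+O\big(\|a\|_{C^1}(\xi\lambda)^{-1/2}\log\xi\big).
\]
\end{lemma}

\begin{proof}
Replace $\varphi$ by a Taylor polynomial of degree $O(\log\xi)$, with an error of at most $\xi^{-2}$ in $C^2$. Consider the inequalities $|\partial_v\varphi|\leq\lambda$ and $|\partial_v^2\varphi|\leq\lambda$, where $v$ is a coordinate vector or a sum of two. Where they all hold, estimate trivially. Partition the rest of the cube according to the first inequality that fails.

Each part meets each line in the corresponding direction $v$ in $O(\log\xi)$ intervals on which $\partial_v\varphi$ is monotone. On each interval, the first or second derivative test \cite[Chapter VIII, \S1.2]{Ste93} gives $O(\|a\|_{C^1}(\xi\lambda)^{-1/2})$.
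\end{proof}

\subsection*{The discrete estimate.}
We return to the branches of \S\ref{sec:geom}. Let $\kappa=\kappa(g)\in(0,1/5)$ be small. Put $M:=L/R$ and $K:=\xi/M$, where
\begin{equation}\label{eq:param}
\begin{aligned}
R&:=L^{1/7},&\xi&=o(L^{6/7}),&&\text{if }g=2,\\
R&:=L^{(1+3\kappa)/11},&\xi&\ll L^{1+\kappa},&&\text{if }g\geq3.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:discrete}
If $\kappa$ is small enough in terms of $g$, then
\[
R^{-2d}M^{-d}\sum_{n\in\ZZ^d}\Big|\sum_{j\in\Phi}F_j(n/M)\Big|^2\ll\xi^{-7/20}+\xi R^{-d}+L^{-\kappa}.
\]
\end{proposition}

The proof occupies the rest of this section. By Poisson summation the left side is
\begin{equation}\label{eq:poisson}
R^{-2d}\sum_{k\in\ZZ^d}\sum_{i,j}\int F_i\overline{F_j}\,e(-\xi\omega\cdot x)\,dx,\qquad\omega:=k/K .
\end{equation}
As $d\geq6$, Corollary \ref{cor:cont} and Proposition \ref{prop:spread} bound the term $k=0$ by $O(\xi R^{-d}+\xi^{-7/20})$. If $K$ is less than a small constant, then $\mathcal R_{ij}(\omega)$ is empty for $k\neq0$, and Lemma \ref{lem:local} finishes the proof. This settles genus two.

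So assume that $d\geq12$ and $K\gg1$. Write $\lessapprox$ for an inequality up to a factor $O(L^{C\kappa})$, with $C$ depending only on $g$. This notation absorbs logarithms, and
\[
K\lessapprox R,\qquad KR^{10}\lessapprox\xi .
\]
The error terms in Lemma \ref{lem:local} are now smaller than any power of $L$. So is $F_j$ wherever $|E_j-1|>\xi^{-1/2}$. We ignore both.

\subsection*{Intersections of two shells.}
Suppose $\theta_{ij}(x_0)=r>0$. Let $s$ be the orthogonal projection of $x-x_0$ to $W_{ij}(x_0)$, and choose $\lambda$ so that $\nabla E_j-\lambda\nabla E_i$ is orthogonal to $\nabla E_i$ at $x_0$. The map
\begin{equation}\label{eq:coord}
x\mapsto\big(E_i,\ (E_j-\lambda E_i)/r,\ s\big)
\end{equation}
has second derivatives $O(1/r)$, and its derivative at $x_0$ is bounded with bounded inverse. So it is biholomorphic and uniformly bi-Lipschitz on the complex ball of radius $cr$ about $x_0$. In particular, if $B$ is the ball of radius $\rho\leq cr$ about $x_0$, then
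\begin{equation}\label{eq:oneball}
\int_B|F_iF_j|\ll\rho^{d-2}/r .
\end{equation}

\begin{lemma}\label{lem:pairs}
For $r\gg R^{-2}$, $\tau\leq r$, and all $u,u'\in\RR$,
\[
\sum_{i,j}\vol\{x\in\tfrac34U:|E_i-u|\leq\tau,\ |E_j-u'|\leq\tau,\ \theta_{ij}\asymp r\}\ll\tau^2R^{2d}r^{d/2-2},
\]
and each summand is $O(\tau^2r^{-2})$. Consequently
\begin{equation}\label{eq:pairs}
\sum_{i,j}\int_{\theta_{ij}\asymp r}|F_iF_j|\ll R^{2d}r^{d/2-2},\qquad\int_{\theta_{ij}\geq r}|F_iF_j|\ll r^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
For each $i$, cover $\{|E_i-u|\leq\tau\}$ by $O(r^{1-d})$ balls of radius $cr$. By Proposition \ref{prop:spread}, $O(R^dr^{d/2})$ indices $j$ contribute in each ball. By \eqref{eq:coord}, each contributes $O(\tau^2r^{d-3})$. For \eqref{eq:pairs}, take $\tau=1/\xi$ and sum over $u,u'\in1+\xi^{-1}\ZZ$, using the decay of $\psi$.
\end{proof}

\subsection*{Reduction to degenerate frequencies.}
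Put $\varrho:=R^{-14/5}$. Call $k\in\ZZ^d\setminus0$ \emph{degenerate} for $(i,j)$ at $x$ if the following hold at $x$, for suitable fixed implied constants:
\begin{enumerate}
\item[(D1)] $|E_i-1|\leq\varrho$, $|E_j-1|\leq\varrho$, and $\theta_{ij}\geq\frac12R^{-1/2}$;
\item[(D2)] $k/K=t(\nabla E_i-\nabla E_j)+O(\varrho)$ for some $|t|\asymp1$, and $|k\cdot x|\leq K\varrho$;
\item[(D3)] $G_j=(1+O(\varrho))G_i$ on $W_{ij}(x)$.
\end{enumerate}
Let $N_{ij}(x)$ be the number of such $k$.

\begin{lemma}\label{lem:reduce}
The terms $k\neq0$ contribute to \eqref{eq:poisson} at most
\[
O(L^{-\kappa})+R^{-2d}\sum_{i,j}\int|F_iF_j|N_{ij}.
\]
\end{lemma}

\begin{proof}
Insert a partition of unity $\vartheta_B$ subordinate to balls $B$ of radius $1/R$, with centers $x_B$ and bounded overlap.

\emph{Small angles.}
For the triples $(B,i,j)$ with $\theta_{ij}(x_B)<R^{-1/2}$, use Lemma \ref{lem:local}. A point $x$ lies in $\mathcal R_{ij}(k/K)$ only if $k$ is within $O(1)$ of a parallelogram of size $O(K)\times O(K\theta_{ij}(x))$. There are $O(K(1+K\theta_{ij}(x)))$ such $k$.

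By \eqref{eq:pairs}, the angles of size $r$, with $R^{-2}\leq r\ll R^{-1/2}$, contribute $\ll K(1+Kr)r^4\lessapprox R^{-1/2}$. For given $i$ and $x$, only $O(1)$ indices $j$ have $\theta_{ij}(x)\leq R^{-2}$. These contribute $\ll K\xi R^{-12}\ll L^{-\kappa}$, by \eqref{eq:param}.

\emph{Large angles.}
Fix a triple with $r:=\theta_{ij}(x_B)\geq R^{-1/2}$. By Lemma \ref{lem:local}, we need only consider those $k$ for which $B$ meets $\mathcal R_{ij}(\omega)$. For these there are $t_0,t_0'\in I$ with
\begin{equation}\label{eq:near}
\omega=t_0\nabla E_i-t_0'\nabla E_j+O(1/R)\qquad\text{throughout }B .
\end{equation}
By Euler's identity, for any $\tau>0$ the number of such $k$ with $|\omega\cdot x_B|\leq\tau$ is $\lessapprox K(1+K\tau)$.

In the coordinates \eqref{eq:coord} at $x_B$, integrate first over a level set $\{E_i=u,\ E_j=u'\}$, with $u,u'=1+O(\xi^{-1/2})$. This set has a holomorphic parametrization $x(s)$ over $|s|\leq cr$, which is uniformly bi-Lipschitz and has second derivatives $O(1/r)$. The Jacobian of $(u,u',s)\mapsto x$ is $\asymp1/r$, with $s$-gradient $O(r^{-2})$. Put $\varphi(s):=\omega\cdot x(s)$.

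Define $\tau:=|\omega\cdot x_B|$ if this is at least $C/R$, and $\tau:=\varrho$ otherwise. Apply Lemma \ref{lem:vdc} to $s\mapsto-\varphi(s/R)$, with $\lambda=c_1\tau R^{-6}$ and $c_1$ small. Then integrate in $u,u'$. The error term is
\begin{equation}\label{eq:err}
\lessapprox R^{2-d}r^{-1}(KR^4\tau)^{-1/2}.
\end{equation}
The other term is the integral of $\vartheta_B|F_iF_j|$ over the points where
\begin{equation}\label{eq:exc}
R|\nabla\varphi|+\|\nabla^2\varphi\|\ll c_1\tau R^{-4}.
\end{equation}

The sum of $(KR^4\tau)^{-1/2}$ over the relevant $k$ is
\[
\lessapprox K(KR^4\varrho)^{-1/2}+\max_{1/R\leq\tau\ll1}K(1+K\tau)(KR^4\tau)^{-1/2}\lessapprox R^{-1/10}.
\]
Only triples with $E_i,E_j=1+O(1/R)$ on $B$ matter. By Lemma \ref{lem:pairs}, $O(R^{3d-2}r^{d/2-2})$ of them have angle of size $r$. So the errors \eqref{eq:err} contribute $\lessapprox R^{-1/10}$ to \eqref{eq:poisson}.

\emph{The remaining points.}
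Suppose that \eqref{eq:exc} holds at $x\in B$, and put $W=W_{ij}(x)$. Write $\omega=t\nabla E_i-t'\nabla E_j+\omega_W$ with $\omega_W\in W$. By \eqref{eq:near} and $r\geq R^{-1/2}$, we have $|t|,|t'|\asymp1$. Also $|\omega_W|\ll|\nabla\varphi|\ll c_1\tau R^{-5}$. Differentiate the constant function $(tE_i-t'E_j)(x(s))$ twice. This gives
\[
\nabla^2\varphi=-(tG_i-t'G_j)(Dx,Dx)+\omega_W\cdot D^2x .
\]
Since $G_i(w)\gg R^{-4}|w|^2$, we conclude that
\begin{equation}\label{eq:prop}
|tG_i(w)-t'G_j(w)|\ll c_1\tau\,G_i(w)\qquad\text{for all }w\in W .
\end{equation}

The eigenvalues of $G_j$ relative to $G_i$ come in reciprocal pairs. So $G_j-G_i$ is non-negative on one subspace of dimension $d/2$ and non-positive on another. Both meet $W$ non-trivially, because $W$ has codimension two. Hence $G_i(w)=G_j(w)$ for some non-zero $w\in W$, and \eqref{eq:prop} gives $|t-t'|\ll c_1\tau$. For $c_1$ small, Euler's identity now yields
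\[
|\omega\cdot x|=|2tu-2t'u'+\omega_W\cdot x|\leq\tau/2 .
\]
This is impossible if $\tau=|\omega\cdot x_B|\geq C/R$ with $C$ large. Thus $\tau=\varrho$, and the estimates just obtained are (D1)--(D3).
\end{proof}

\subsection*{An incidence bound.}
One pair of shells can have many degenerate frequencies, but on average it does not.

\begin{lemma}\label{lem:incidence}
We have $\sum_{i,j}\int|F_iF_j|N_{ij}^2\lessapprox R^{2d}$.
\end{lemma}

\begin{proof}
Two non-parallel integer vectors $k,k'$ make an angle at least $1/(|k||k'|)$. The degenerate $k$ at $x$ have length $O(K\theta_{ij})$, and make an angle $O(\varrho/\theta_{ij})$ with one line. Since $K^2\varrho=o(1)$, they are all multiples of one primitive vector $k_0$. So $N_{ij}\ll K\theta_{ij}/|k_0|$.

Cover $\frac12U$ by balls $B$ of radius $\varrho$, with centers $x_B$ and bounded overlap. Given $B$, put $z_j:=\nabla E_j(x_B)$ and
\begin{align*}
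\Phi_B&:=\{j:|E_j(x_B)-1|\leq C\varrho\},\\
\mathcal P_B&:=\{k_0\text{ primitive}:|k_0|\leq CK,\ |k_0\cdot x_B|\leq CK\varrho\}.
\end{align*}
Let $n(B,k_0)$ be the number of pairs $i,j\in\Phi_B$ for which $|z_i-z_j|\gg R^{-1/2}$ and $z_i-z_j$ is within $O(\varrho)$ of $\RR k_0$. By \eqref{eq:oneball}, the sum to be estimated is
\begin{equation}\label{eq:inc}
\ll\varrho^{d-2}\sum_B\sum_{k_0\in\mathcal P_B}(K/|k_0|)^2\,n(B,k_0).
\end{equation}

Given $B$ and $k_0$, cover $\RR^d$ by tubes of radius $O(\varrho)$ parallel to $k_0$, with bounded overlap, so that each pair counted lies in one tube. Consider a tube that contains such a pair, and suppose it contains $z_j$ for $m$ indices $j\in\Phi_B$. By Proposition \ref{prop:spread}, a maximal $R^{-2}$-separated subset of these points has $\asymp m$ elements, and it has at least two. Order this subset along the tube. Call two consecutive elements a \emph{link}, and their distance its \emph{length}.

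As $\varrho=o(R^{-2})$, the lengths of the links in a tube add up to $O(1)$. So by the Cauchy--Schwarz inequality, $m^2$ is at most a constant times the sum of their reciprocals. Moreover, there are $O(\#\Phi_B)$ links for each $(B,k_0)$. A second use of Cauchy--Schwarz bounds \eqref{eq:inc} by $O(\varrho^{d-2}\Sigma_1^{1/2}\Sigma_2^{1/2})$, where
\[
\Sigma_1:=\sum_B\sum_{k_0\in\mathcal P_B}(K/|k_0|)^4\,\#\Phi_B,\qquad
\Sigma_2:=\sum_B\sum_{k_0\in\mathcal P_B}\sum_{\text{links}}(\text{length})^{-2}.
\]

By polar coordinates, the set $\{|E_j-1|\ll\varrho,\ |k_0\cdot x|\ll K\varrho\}$ has volume $O(\varrho^2K/|k_0|)$. Hence
\[
\Sigma_1\ll\varrho^{2-d}R^d\sum_{0<|k_0|\leq CK}(K/|k_0|)^5\ll\varrho^{2-d}R^dK^d\lessapprox\varrho^{2-d}R^{2d}.
\]

A link $(i,j)$ of length $\asymp r$ has $\theta_{ij}(x_B)\asymp r$, by Euler's identity. By Lemma \ref{lem:pairs}, such links come from $O(\varrho^{2-d}R^{2d}r^{d/2-2})$ triples $(B,i,j)$. A triple determines the line $\RR k_0$ up to an angle $O(\varrho/r)$. So it occurs $O(1)$ times if $r\geq CK^2\varrho$, and $O(K(1+K\varrho/r)^{d-1})$ times in any case. For $R^{-2}\leq r\lessapprox R^{-4/5}$ and $d\geq12$,
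\[
K(1+K\varrho/r)^{d-1}r^{d/2-4}\lessapprox R^{1-\frac45(d/2-4)}+R^{(44-4d)/5}\ll1 .
\]
Summing over dyadic $r$ gives $\Sigma_2\lessapprox\varrho^{2-d}R^{2d}$, and the lemma follows.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:discrete}]
Put $r:=R^{-b/144}$. If $N_{ij}(x)>0$ and $\theta_{ij}(x)\geq r$, then $\{i,j\}$ is flat, by (D3). So \eqref{eq:pairs} and Proposition \ref{prop:flat} give
\[
\sum_{i,j}\int_{N_{ij}>0}|F_iF_j|\ll R^{2d}r^4+R^{2d-b/24}r^{-2}\ll R^{2d-b/36}.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:incidence}, the last term in Lemma \ref{lem:reduce} is $\lessapprox R^{-b/72}$. This is $O(L^{-\kappa})$ if $\kappa$ is small in terms of $g$.
\end{proof}

\section{Equidistribution in windows}\label{sec:equi}

\subsection*{Outline of this section.}
We state the main theorems for a general multi-curve, reduce them to a bound on high frequencies, and obtain that bound from \S\ref{sec:moments}.

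\subsection*{The general statements.}
For an ordered, oriented simple closed multi-curve $\vg$, put
\[
\eta^{L,h}_{X,\vg}:=\frac1{d\,hL^{d-1}}\sum_{\substack{\va\in\Mod_g\cdot\vg\\L\leq\ell_X(\alpha)\leq L+h}}\delta_{\Xi^1(X,\va)} .
\]
Recall that $h=o(L)$. Let $\kappa=\kappa(g)$ be as in Proposition \ref{prop:discrete}.

\begin{theorem}\label{thm:every}
Suppose that $g\geq3$ and $h\geq L^{-\kappa}$, or that $g=2$ and $h/L^{1/7}\to\infty$. Then for every $X\in\mathcal M_g$ and every bounded continuous $f\colon\MRG\to\RR$,
\begin{equation}\label{eq:general}
\lim_{L\to\infty}\int f\,d\eta^{L,h}_{X,\vg}=c_{\vg}\int f\,d\eta .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:random}
Let $g\geq2$. Then \eqref{eq:general} holds in measure on $\mathcal M_g$, for every bounded continuous $f$, if and only if $hL^{d-1}\to\infty$.
\end{theorem}

\subsection*{From wide windows to narrow ones.}
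Convergence of total masses rules out escape of mass. So it suffices to treat $f\geq0$ constant or compactly supported, as in \S\ref{sec:geom}. Consider the measure on $\RR$ given by
\[
\nu_L:=L^{-d}\sum_{\va\in\Mod_g\cdot\vg}f(\Xi^1(X,\va))\,\delta_{\Ext_X(\alpha)/L^2}.
\]
By Theorem \ref{thm:AC}, it converges to the measure with density $\varpi(u):=\frac d2u^{d/2-1}c_{\vg}\int f\,d\eta$ on $u>0$. Define $T$ by $1+1/T=(1+h/L)^2$, so that $T\sim L/(2h)\to\infty$. Then \eqref{eq:general} says that
\begin{equation}\label{eq:goal}
T\nu_L[1,1+1/T]\to\varpi(1).
\end{equation}

Fix a Schwartz function $\zeta$ such that $\widehat\zeta$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\Psi$ be a Schwartz function with $\widehat\Psi$ compactly supported, and let $\xi_0$ be a power of two. Then
\[
\Psi_T=\psi^{(0)}_{\xi_0}+\sum_{\xi_0<\xi\ll T}\psi^{(\xi)}_\xi ,
\]
where $\xi$ runs over powers of two and
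\[
\widehat{\psi^{(0)}}(t):=\widehat\zeta(t)\widehat\Psi(\xi_0t/T),\qquad
\widehat{\psi^{(\xi)}}(t):=(\widehat\zeta(t)-\widehat\zeta(2t))\widehat\Psi(\xi t/T).
\]
The functions $\psi^{(\xi)}$ form a family of the kind allowed in \S\ref{sec:moments}.

\begin{lemma}\label{lem:taub}
Let $\nu'_L$ be positive measures of bounded mass. Suppose that:
\begin{enumerate}
\item on $(1/2,2)$, every weak-$\star$ limit point of $\nu'_L$ has a density within $\varepsilon$ of $\varpi$;
\item for every $\Psi$, we have $\displaystyle\lim_{\xi_0\to\infty}\limsup_{L\to\infty}\sum_{\xi_0<\xi\ll T}\Big|\int\psi_\xi^{(\xi)}d\nu'_L\Big|=0$.
\end{enumerate}
Then $\limsup_{L}|T\nu'_L[1,1+1/T]-\varpi(1)|\leq\|\zeta\|_1\varepsilon$.

If the measures depend on a parameter in a finite measure space and have uniformly bounded mass, if (1) holds pointwise, and if (2) holds in $L^1$, then the conclusion holds in $L^1$ for the normalized measure, with twice the constant.
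\end{lemma}

\begin{proof}
For fixed $\xi_0$, the function $\psi^{(0)}$ converges uniformly to $\widehat\Psi(0)\zeta$ as $L\to\infty$. Letting $L\to\infty$ and then $\xi_0\to\infty$ gives
\[
\limsup_{L}\Big|\int\Psi_T\,d\nu'_L-\widehat\Psi(0)\varpi(1)\Big|\leq|\widehat\Psi(0)|\,\|\zeta\|_1\varepsilon .
\]
Apply this to majorants and minorants $\Psi$ of the indicator of $[0,1]$, with integrals arbitrarily close to $1$. With a parameter, the term involving $\psi^{(0)}$ is uniformly bounded, so Fatou's lemma applies to it.
\end{proof}

\subsection*{Every surface.}

\begin{proof}[Proof of Theorem \ref{thm:every}]
Take $R$ and $M$ as in \eqref{eq:param}. By the hypothesis on $h$, all $\xi\ll T$ are allowed there, and $T=o(R^d)$. Fix $\varepsilon>0$.

\emph{Cutoffs.}
Choose a compact set $\mathcal K\subseteq\PMF$ of directions whose differentials on $X$ lie in $\cQ$, such that the closure of its complement has $\mu^X$-measure less than $\varepsilon$. Choose $\beta$ as in \S\ref{sec:geom}, equal to $1$ on the differentials with direction in $\mathcal K$ and area in $[1/2,2]$. Apply Lemma \ref{lem:typical} to a compact neighborhood of $\mathcal K$. Let $\mathcal C'$ be the $1$-neighborhood of the resulting cone $\mathcal C$.

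By a partition of unity, there are finitely many pairs, each consisting of a box as in Proposition \ref{prop:branch} and a function $\chi$, such that $\sum_\chi\sum_{\phi\in\Mod_g}\chi\circ\phi$ is at most $1$ everywhere and equals $1$ on the part of $\mathcal C'$ with area in $[1/2,2]$. Let $\Phi_\chi$ be the corresponding sets of branches. With $p_\alpha:=\JS(X,\alpha/L)$, put
\[
w(\alpha):=\beta(p_\alpha)\sum_\chi\sum_{\phi\in\Phi_\chi}\chi(\phi\,\ar_Rp_\alpha)\in[0,1].
\]
Let $\nu^w_L$ be the measure $\nu_L$ with these weights inserted.

Let $Z$ be the set of directions that lie outside $\mathcal K$, or whose differential $p$ has $\ar_Rp\notin\mathcal C'$ or $D(p,R)>R^{1-b}$. If $[\alpha]\notin Z$ and $p_\alpha$ has area in $[1/2,2]$, then $w(\alpha)=1$.

Near $\mathcal K$, moving a direction by $O(L^{-1/2})$ moves $\ar_Rp$ along a path of AGY length $O(R^2L^{-1/2})=o(1)$. If $\ar_Rp\in\mathcal C$, this path stays in $\mathcal C'$, and $D(p,R)$ changes by a bounded factor. So by Lemma \ref{lem:typical}, the $O(L^{-1/2})$-neighborhood of $Z$ has measure at most $3\varepsilon$ for large $L$. Proposition \ref{prop:shell} now gives, for large $L$,
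\begin{equation}\label{eq:discard}
(\nu_L-\nu^w_L)(\mathcal I)\leq C\varepsilon|\mathcal I|,
\end{equation}
both for $\mathcal I=[1,1+1/T]$ and for each fixed interval $\mathcal I\subset(1/2,2)$. Here $C$ is independent of $\varepsilon$.

\emph{The bilinear sum.}
In the term of $\nu_L^w$ indexed by $\chi$ and $\phi$, change variable from $\va$ to $\phi\va$. If the term is non-zero, then $\phi\alpha=M\lambda_{n/M}$ for some $n\in\ZZ^d\cap MU$. In that case $p_\alpha=p_\phi(n/M)$, and $\Xi^1(X,\va)=\Xi^1(q_\phi(n/M),\phi\va)$. Hence $\nu^-_L\leq\nu^w_L\leq\nu^+_L$, where
\[
\nu_L^\pm:=L^{-d}\sum_\chi\sum_nf^\pm(n)\sum_{\phi\in\Phi_\chi}a_\phi(n/M)\,\delta_{E_\phi(n/M)} .
\]
These measures have bounded mass, since $\#\Phi_\chi\ll R^d$. By Lemma \ref{lem:plaque}, the mass of $\nu_L^+-\nu_L^-$ tends to zero. So by \eqref{eq:discard}, both satisfy hypothesis (1) of Lemma \ref{lem:taub}, with $C\varepsilon$ in place of $\varepsilon$.

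Since $f^\pm$ is bounded, the Cauchy--Schwarz inequality in $n$ and Proposition \ref{prop:discrete} give
\[
\Big|\int\psi^{(\xi)}_\xi d\nu^\pm_L\Big|\ll\big(\xi^{-7/20}+\xi R^{-d}+L^{-\kappa}\big)^{1/2}.
\]
The sum over $\xi$ is $O(\xi_0^{-7/40}+(T/R^d)^{1/2}+L^{-\kappa/2}\log L)$, which proves hypothesis (2). By Lemma \ref{lem:taub} and \eqref{eq:discard}, the limit \eqref{eq:goal} holds up to an error $C'\varepsilon$, with $C'$ independent of $\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\subsection*{Random surfaces.}
Here no flow is needed. We apply Corollary \ref{cor:cont} with $X$ as the variable and with one shell for each multi-curve.

\begin{proof}[Proof of Theorem \ref{thm:random}]
\emph{Necessity.}
Suppose that $hL^{d-1}$ is bounded along a sequence. Along it, every atom of $\eta^{L,h}_{X,\vg}$ has mass at least some $c>0$. As $\eta$ has no atoms, there are continuous functions $0\leq f_1\leq f_2\leq1$, with $f_2=1$ on the support of $f_1$, such that $\int f_1\,d\eta>0$ and $c_{\vg}\int f_2\,d\eta<c/2$. For every $X$, either $\int f_1\,d\eta^{L,h}_{X,\vg}=0$ or $\int f_2\,d\eta^{L,h}_{X,\vg}\geq c$. So convergence in measure fails for $f_1$ or for $f_2$.

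\emph{Sufficiency: cutoffs.}
Now suppose that $hL^{d-1}\to\infty$, that is, $T=o(L^d)$. We prove \eqref{eq:goal} in $L^1(\Omega)$ for each compact coordinate cube $\Omega\subset\mathcal T_g$. Fix $\varepsilon>0$.

The set of $(X,[\lambda])\in\Omega\times\PMF$ with $\JS(X,\lambda)\notin\cQ$ is compact and has null fibers over $\Omega$. So for some $\sigma>0$, all fibers of its closed $2\sigma$-neighborhood have measure at most $\varepsilon$. Near any point of $\cQ$, the pair $(X,x)$ is a system of analytic coordinates. Choose finitely many smooth functions $\chi\geq0$, each compactly supported in a small product of balls in these coordinates that lies inside a box. Choose them so that $\sum\chi\leq1$, with equality on the differentials over $\Omega$ that have area in $[1/2,2]$ and lie outside the $\sigma$-neighborhood. Put $w(X,\alpha):=\sum_\chi\chi(\JS(X,\alpha/L))$.

For fixed $\mathcal I$, the bound \eqref{eq:discard} holds at each $X\in\Omega$, because rescaled counting measures on integral multi-curves converge to $\mu$. For $\mathcal I=[1,1+1/T]$, we claim that it holds after integration over $\Omega$.

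To see this, divide $\Omega$ into cubes of a small diameter $s\leq\sigma$. By Gardiner's formula and compactness, we may assume that on each cube, and for each $\lambda$, some partial derivative of $\log\Ext_X(\lambda)$ is bounded away from zero in terms of $\Omega$ alone. A given $\alpha$ then lies in the window only for a subset of the cube of volume $O(s^{d-1}/T)$. Suppose that $w<1$ somewhere on this subset. Then, at the center $X_0$ of the cube, $\ell_{X_0}(\alpha)=L(1+O(s))$ and $[\alpha]$ lies in the fiber of the $2\sigma$-neighborhood. For large $L$ there are $O(\varepsilon sL^d)$ such $\alpha$. Summing over the $O(s^{-d})$ cubes proves the claim, with a constant independent of $\varepsilon$.

\emph{Sufficiency: high frequencies.}
Take $M=L$ in the definition of $f^\pm$. Then $\nu^w_L$ lies between the two measures
\[
\nu^\pm_L:=L^{-d}\sum_\chi\sum_nf^\pm(n)\,\chi(X,n/L)\,\delta_{E_n(X)},\qquad E_n(X):=\Ext_X(\lambda_{n/L}).
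\]
By Lemma \ref{lem:plaque} and \eqref{eq:discard}, these satisfy hypothesis (1) of Lemma \ref{lem:taub}, with $C\varepsilon$ in place of $\varepsilon$.

For each $\chi$, apply Corollary \ref{cor:cont} in the variable $X$. The family is indexed by the $O(L^d)$ points $n$ with $f^\pm(n)\neq0$, and the amplitudes are $a_n(X):=f^\pm(n)\chi(X,n/L)$. By Gardiner's formula, the direction of $\nabla E_n(X)$ is a uniformly bi-Lipschitz function of the direction of $n$. Counting lattice points in a cone gives $m(r)\ll L+L^dr^{d-1}$. Moreover $m(r)\ll1$ for $r\leq cL^{-2}$, because distinct foliations in $\Mod_g\cdot\gamma$ are never proportional. Since $d\geq6$, we obtain
\[
\Big\|\int\psi^{(\xi)}_\xi d\nu_L^\pm\Big\|^2_{L^2(\Omega)}\ll
\begin{cases}
L^{-1/2}+\xi^{-5/4}&\text{if }\xi\leq L^{9/2},\\
\xi L^{-d}+\xi^{-10}&\text{if }\xi>L^{9/2}.
\end{cases}
\]
The sum of the square roots over $\xi$ is $O(\xi_0^{-5/8}+L^{-1/4}\log L+(T/L^d)^{1/2})$. So hypothesis (2) of Lemma \ref{lem:taub} holds in $L^1(\Omega)$. Apply that lemma and let $\varepsilon\to0$.
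\end{proof}

\end{document}
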